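\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lasu}{\mathfrak L}
\newcommand{\hL}{\widehat{\mathbb L}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\lc}{\mathrm{lc}}

\title[Realization of Lie models and $\Q$-good finite complexes]{The homology of the realization of a Lie model and $\Q$-good finite complexes}
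\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Buijs, F\'elix, Murillo and Tanr\'e proved that the realization of the complete Lie model of a finite connected simplicial set $X$ is, apart from an external point, the Bousfield-Kan completion $\Q_\infty X$. We determine exactly when this space is a rationalization of $X$. Either it is nilpotent and has the rational homology of $X$, or one of its rational homology groups, in degree at most $(\dim X+2)^2/4$, has the dimension of the continuum. In particular, a finite complex is $\Q$-good if and only if its $\Q$-completion is nilpotent. The bound on the degree is asymptotically sharp. The criterion extends to spaces with finite Betti numbers which have finite category or solvable fundamental group, and it fails for arbitrary spaces.
\end{abstract}

\maketitle

\section*{Introduction}

Simplicial sets and complete differential graded Lie algebras (cdgl's) over $\Q$ are related by the {\em model} and {\em realization} functors of Buijs, F\'elix, Murillo and Tanr\'e,
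$$
\xymatrix{{\bf SSet}\ar@<0.75ex>[r]^-{\lasu}&{\bf cDGL}.\ar@<0.75ex>[l]^-{\langle-\rangle}}
$$
These form a Quillen pair, and the main theorem of \cite{BFMT} states that, for a finite connected $X$, the space $\langle\lasu_X\rangle$ is the disjoint union of a point and of
$$\langle\lasu_X^a\rangle\simeq\Q_\infty X .$$
Here $\lasu^a_X$ is the component of the model at a vertex $a$, and $\Q_\infty X$ is the Bousfield-Kan completion. The finiteness hypothesis has since been removed by F\'elix, Fuentes and Murillo \cite{FFM}, and Campos and Fuentes \cite{CF} have given an unpointed version.

If $X$ is simply connected, $\langle\lasu_X^a\rangle$ is the rationalization of $X$. In general, the results above do not decide whether it even has the rational homology of $X$, that is, whether $X$ is {\em $\Q$-good}. Our main result settles this on the whole range of the theorem of \cite{BFMT}. Homology is taken with rational coefficients, and $\fc=2^{\aleph_0}$.

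\begin{theorem}\label{main}
Let $X$ be a connected simplicial set with $\dim H_*(X)<\infty$, for instance a finite one, and let $e$ be the largest integer with $H_e(X)\ne0$. Then exactly one of the following holds.
\begin{enumerate}
\item[(a)] $H(\lasu_X^a)$ is of finite type, $\langle\lasu_X^a\rangle\simeq\Q_\infty X$ is a nilpotent rational space, and $X\to\Q_\infty X$ induces an isomorphism in homology.
\item[(b)] $H_i(\lasu_X^a)$ is infinite dimensional for some $i<e$, and
$$\dim H_n\bigl(\langle\lasu_X^a\rangle\bigr)=\fc\quad\text{for some}\quad n\le (e+2)^2/4 .$$
\end{enumerate}
In particular, $X$ is $\Q$-good if and only if $\Q_\infty X$ is nilpotent.
\end{theorem}

The theorem comes from a general obstruction. In its statement, the quotient $\Lambda V/(U)$ plays the role of a covering of $X$ whose group is nilpotent of rank $k$.

\begin{theorem}\label{obstruction}
Let $(\Lambda V,d)$ be the minimal Sullivan model of a connected simplicial set $X$ with finite Betti numbers. Let $U\subset V^1$ be a subspace of finite dimension $k$ with $dU\subset\Lambda U$. If $H^q(\Lambda V/(U))$ is infinite dimensional, then $\dim H_n(\langle\lasu_X^a\rangle)=\fc$ for some $n\le(k+1)q$.
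\end{theorem}

This also applies to many infinite dimensional spaces.

\begin{theorem}\label{finitetype}
Let $X$ be a connected simplicial set with finite Betti numbers. Suppose that $|X|$ has finite Lusternik-Schnirelmann category, or that $\pi_1(X)$ is solvable. Then either {\rm(a)} holds, or $\dim H_n(\langle\lasu_X^a\rangle)=\fc$ for some $n$. In particular, $X$ is $\Q$-good if and only if $\Q_\infty X$ is nilpotent.
\end{theorem}

In \cite{FFM}, the Quillen pair is shown to restrict to an equivalence between nilpotent rational spaces and homologically nilpotent connected cdgl's. We deduce that no further finitely generated free cdgl can be added to this equivalence.

\begin{corollary}\label{counit}
Let $L=(\hL(Z),d)$ with $Z=Z_{\ge0}$ finite dimensional. The counit $\lasu^a_{\langle L\rangle}\to L$ is a quasi-isomorphism if and only if $H(L)$ is of finite type.
\end{corollary}

Finally, the bound on the degree is asymptotically optimal, and some finiteness hypothesis is necessary.

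\begin{theorem}\label{sharp}\mbox{}
\begin{enumerate}
\item[(i)] For each $e\ge2$ there is a finite connected complex $X$ of dimension $e$ which satisfies {\rm(b)}, and such that $\dim H_n(\Q_\infty X)<\infty$ for all $n\le(e+1)^2/4$.
\item[(ii)] There is a metabelian group $G$ such that $BG$ is $\Q$-good and $\Q_\infty BG$ is not nilpotent.
\end{enumerate}
\end{theorem}

We do not know whether the conclusion of Theorem~\ref{finitetype} holds for every space with finite Betti numbers.

\medskip
Let us review the earlier work on this question. Nilpotent spaces are $\Q$-good \cite{BK}. Bousfield exhibited finite complexes which are bad for $p$-completion \cite{Bo}. The first finite $\Q$-bad complex, $S^1\vee S^1$, was found much later by Ivanov and Mikhailov \cite{IM}. The closest result to ours is due to Golub \cite{Go}: a wedge $A\vee B$ of connected complexes with $H_1(A)\neq0$ and $\widetilde H_*(B)\ne0$ is $\Q$-bad, and its completion has homology of dimension at least $\fc$ in degree $2m$, where $m$ is the lowest degree of $\widetilde H_*(B)$. That theorem needs no finiteness hypothesis, but it relies on the wedge decomposition. Both \cite{IM} and \cite{Go} construct explicit cycles and detect them by means of power series. For $e=1$ and $e=2$, our bound gives the degrees $2$ and $4$ found there for $S^1\vee S^1$ and $S^1\vee S^2$.

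F\'elix, Halperin and Thomas \cite{FHT2} asked whether the realization of the minimal model of $X$ must be a Sullivan space when it has the cohomology of $X$; see \cite[Question 1]{Zh}. The answer is positive for the spaces of Theorems~\ref{main} and \ref{finitetype}. The preprint \cite{Zh}, in its version of September 2024, asserts that this cohomological condition holds whenever the Betti numbers are finite. Its proof commutes simplicial chains with an inverse limit, and the assertion is incompatible with \cite{IM}, \cite{Go} and Theorem~\ref{main}.

\medskip
Our proof does not construct uncountable families of cycles. The completion $Y$ is a simplicial Polish space. If its homology has dimension less than $\fc$, a Baire category argument shows that cycles can be filled continuously. Nearby cycles can then be filled simultaneously, and this forces a vanishing property for the fibre powers of $Y$ over a nilpotent quotient (Section~\ref{sec:baire}). A growth estimate on tensor powers shows that this property fails as soon as a nilpotent covering has an infinite Betti number (Section~\ref{sec:tensor}).

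The use of descriptive set theory is in the spirit of Shelah's theorem on fundamental groups of compact metric spaces and of its proof by Pawlikowski \cite{Sh,Pa}. Finite generation of tensor powers under a diagonal action was studied by Bieri and Groves \cite{BiG}. The Wang sequence arguments of Section~\ref{sec:proofs} follow ideas of Milnor \cite{Mil} and Jessup \cite{Je}.

\tableofcontents

\section{Realizations as inverse limits}\label{sec:limits}

Simplicial chains are not normalized, and $\sharp$ denotes the linear dual. Every Sullivan algebra $(\Lambda V,d)$ considered here is minimal, with $V=V^{\ge1}$ of at most countable dimension. This includes the minimal models of connected spaces with finite Betti numbers. We may then fix a homogeneous basis $v_1,v_2,\dots$ of $V$ such that
$$dv_m\in\Lambda V(m-1),\quad\text{where}\quad V(m)=\operatorname{span}(v_1,\dots,v_m).$$
If $U\subset V^1$ has dimension $k$ and $dU\subset\Lambda U$, the basis can be chosen so that $U=V(k)$. Indeed, start with a basis of $U$ adapted to the subspaces $U\cap V(m)$, and continue with the $v_m$ which are not in $U+V(m-1)$.

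Let $\langle\Lambda V\rangle_S=\Hom(\Lambda V,A_{PL}(\Delta^\bullet))$ be the Sullivan realization, and write
$$Y=\langle\Lambda V\rangle_S,\qquad Y(m)=\langle\Lambda V(m)\rangle_S,\qquad F(m)=\langle\Lambda V/(V(m))\rangle_S .$$
We use the following standard facts \cite{BG,FHT2}.
\begin{enumerate}
\item[$\bullet$] These are Kan complexes with one vertex, $Y(m)$ is countable, and $Y=\varprojlim Y(m)$.
\item[$\bullet$] The map $Y(m+1)\to Y(m)$ is a principal fibration with fibre $K(\Q,|v_{m+1}|)$. The projection $p_m\colon Y\to Y(m)$ is a Kan fibration with fibre $F(m)$.
\item[$\bullet$] There are bijections $\pi_i(Y)\cong(V^i)^\sharp$.
\item[$\bullet$] Integration gives a natural cochain map $\Lambda V\to C^*(Y)$. If $V$ is of finite type, this map is a quasi-isomorphism and $Y$ is a nilpotent rational space.
\end{enumerate}

\begin{theorem}\label{known}
Let $X$ be a connected simplicial set with finite Betti numbers and minimal model $\Lambda V$.
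\begin{enumerate}
\item {\rm\cite[Theorem 12.2]{BG}} The canonical map $X\to Y$ is equivalent to the completion $X\to\Q_\infty X$.
\item {\rm\cite{BFMT}, \cite[Theorem 0.1]{FFM}} We have $\langle\lasu_X^a\rangle\simeq\Q_\infty X$ and $H_i(\lasu^a_X)\cong\pi_{i+1}(\Q_\infty X)$.
\end{enumerate}
\end{theorem}

The minimal Lie model of such an $X$ is generated by $s^{-1}\widetilde H_*(X)$, see \cite[Section 1]{FFM}. Hence $H_i(\lasu^a_X)$ is an inverse limit of finite dimensional spaces, and it is finite dimensional exactly when it is countable. Therefore
\begin{equation}\label{dictionary}
\dim H_i(\lasu_X^a)<\infty\iff\dim V^{i+1}<\infty .
\end{equation}

We give each set of simplices $Y_j=\varprojlim Y(m)_j$ the inverse limit topology, which is the topology of pointwise convergence on $\Lambda V$. It is a zero-dimensional Polish space, and the sets $F(m)_j$ form a basis of neighbourhoods of the base point. In particular, $\dim H_j(Y)\le\fc$. Integration takes its values in the subcomplex $C^*_{\lc}(Y)$ of locally constant cochains, whose cohomology we denote by $H^*_{\lc}(Y)$.

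\begin{lemma}\label{injective}
For every Sullivan algebra as above, the map $H^*(\Lambda V)\to H^*_{\lc}(Y)$ is injective.
\end{lemma}

\begin{proof}
Fix $n$. We construct a tower of finite simplicial sets $K(m)$, with compatible maps $K(m)\to Y(m)$ whose relative homology vanishes in degrees $\le n$.

Let $K(0)$ be a point. Given $K(m)$, set $E=K(m)\times_{Y(m)}Y(m+1)$ and $t=|v_{m+1}|$. The fibration $Y(m+1)\to Y(m)$ is principal with connected fibre. By the Serre spectral sequence, the relative homology of $E\to Y(m+1)$ vanishes in degrees $\le n$.

The space $|E|$ is the homotopy fibre of a map $|K(m)|\to K(\Q,t+1)$. Since $K(m)$ is finite, this map lifts to $K(c^{-1}\Z,t+1)$ for some integer $c\ge1$. The homotopy fibre $E'$ of the lift maps to $|E|$ by a rational homology equivalence. Moreover, $E'$ fibres over a finite complex with fibre $K(\Z,t)$, so it has the homotopy type of a CW-complex with finite skeleta. Choose an $n$-connected map from a finite simplicial complex to $E'$. A simplicial approximation of its composite with $E'\to|E|$ is the required map $K(m+1)\to E$.

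Now let $K=\varprojlim K(m)$. It maps continuously to $Y$. Each $K_j$ is a limit of finite sets, so $C^*_{\lc}(K)=\varinjlim C^*(K(m))$. The composite
$$H^n(\Lambda V)=\varinjlim H^n(Y(m))\longrightarrow H^n_{\lc}(Y)\longrightarrow H^n_{\lc}(K)=\varinjlim H^n(K(m))$$
is a direct limit of injections, and the lemma follows.
\end{proof}

For $r\ge1$ and $m\ge k$, consider the projection
$$
\pi^r_{k,m}\colon\underbrace{\Lambda V\otimes_{\Lambda V(k)}\dots\otimes_{\Lambda V(k)}\Lambda V}_{r}\longrightarrow\bigl(\Lambda V/(V(m))\bigr)^{\otimes r}.
$$
Its realization is the inclusion of $F(m)^r$ in the fibre power $Y\times_{Y(k)}\dots\times_{Y(k)}Y$. The next two sections give opposite conclusions about these maps.

\section{Continuous fillings}\label{sec:baire}

A {\em parameter space} is a zero-dimensional Polish space. Any open cover of such a space is refined by a countable partition into open sets. For a parameter space $S$, let $Y^S$ be the simplicial set whose $j$-simplices are the continuous maps $S\to Y_j$.

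\begin{definition}
A {\em family of $j$-chains} over $S$ is given by a partition of $S$ into open sets $S_\alpha$ and by chains $c_\alpha\in C_j(Y^{S_\alpha})$. Two such data are identified when they agree on a common refinement. The families form a chain complex $\cC_*(S)$.

A family is {\em locally constant} if the $c_\alpha$ can be chosen in $C_j(Y)\subset C_j(Y^{S_\alpha})$. It is {\em tame} if it is the sum of a boundary and of a locally constant family.
\end{definition}

Families pull back along continuous maps, and $\cC_*(\mathrm{pt})=C_*(Y)$. Tame families form a subspace which is stable under pullback, and a family which is locally tame is tame.

Let $\iota_j\in\cC_j(Y_j)$ be the simplex given by the identity of $Y_j$. For any $b\in\cC_l(Y_j)$, the rule $\phi\mapsto\phi^*b$ on simplices $\phi\colon S\to Y_j$ defines the unique linear map $\cC_j(S)\to\cC_l(S)$ which is natural in $S$ and sends $\iota_j$ to $b$.

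\medskip
We need the following classical results. The numbers refer to \cite{Ke}.
\begin{enumerate}
\item[(D1)] Analytic sets have the Baire property (21.6). A Baire measurable map between Polish spaces is continuous on a dense $G_\delta$ (8.38).
\item[(D2)] An analytic equivalence relation on a nonempty Polish space, all of whose classes are meagre, has $\fc$ classes. This combines the theorems of Kuratowski-Ulam (8.41) and Mycielski (19.1).
\item[(D3)] If $R\subset S\times D$ is a Borel subset of a product of Polish spaces, there is a Baire measurable map $b\colon S\to D$ with $(s,b(s))\in R$ for every $s$ in the projection of $R$ (Jankov-von Neumann, 18.1).
\item[(D4)] A continuous open surjection from a Polish space onto a parameter space has a continuous section (Michael \cite{Mi}).
\end{enumerate}

We begin with a general position statement.

\begin{lemma}\label{position}
Let $K$ be a finite ordered simplicial complex and let $G\subset Y_j$ be a dense $G_\delta$. Any simplicial map $f\colon K\to Y^S$ is homotopic to a map $f'$ such that $f'(x)\colon S\to Y_j$ takes its values in $G$, for every non-degenerate $j$-simplex $x$ of $K$.
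\end{lemma}

\begin{proof}
The sets $M=\Hom(K,Y)$ and $P=\Hom(K\times\Delta^1,Y)$ are limits of towers of countable sets, and hence are parameter spaces. Restriction to $K\times\{0\}$ is a continuous surjection $\ev\colon P\to M$. It is open, by the homotopy lifting property of the maps $p_m$.

For a non-degenerate $j$-simplex $x$, define $\ev_x\colon P\to Y_j$ by $\ev_x(\Phi)=\Phi(x,1)$. We claim that $\ev_x$ is open on each fibre $\ev^{-1}(g)$. Let $\Phi$ be in this fibre, and let $\sigma\in Y_j$ satisfy $p_m\sigma=p_m\Phi(x,1)$. The fibres of the Kan fibration $\Map(\Delta^j,Y)\to\Map(\Delta^j,Y(m))$ are equivalent to $F(m)$, so they are connected. Therefore the restriction of $p_m\Phi$ to $x\times\Delta^1$ lifts to a homotopy from $g(x)$ to $\sigma$. As $x\colon\Delta^j\to K$ is injective, this homotopy and $g$ define a map on $(K\times\{0\})\cup(x\times\Delta^1)$. Extend it to a lift $\Phi'\in P$ of $p_m\Phi$. Then $\ev(\Phi')=g$ and $\ev_x(\Phi')=\sigma$, which proves the claim.

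It follows that the $G_\delta$ set $P'=\bigcap_x\ev_x^{-1}(G)$ is dense in every fibre of $\ev$. Thus $\ev\colon P'\to M$ is still an open surjection, and by (D4) it has a continuous section $\lambda$. Regard $f$ as a continuous map $S\to M$. Then $\lambda\circ f$ is the required homotopy $K\times\Delta^1\to Y^S$.
\end{proof}

\begin{proposition}\label{contraction}
Suppose that $\dim H_j(Y)<\fc$ for all $j\le n$. Then, for $j\le n$, there are linear maps $h\colon\cC_j(S)\to\cC_{j+1}(S)$ and $\rho\colon\cC_j(S)\to\cC_j(S)$, natural in $S$, such that the values of $\rho$ are locally constant and
$$\partial h+h\partial=\id-\rho .$$
\end{proposition}

\begin{proof}
In degree $0$ take $h=0$ and $\rho=\id$. Suppose that $h$ and $\rho$ are defined in degrees less than $j$, and set $\zeta=\id-h\partial$ in degree $j$. Then $\partial\zeta=\rho\partial$, and $\zeta$ is the identity on cycles. It suffices to prove that $\zeta(\iota_j)$ is tame. Indeed, a decomposition $\zeta(\iota_j)=\partial b+c$ with $c$ locally constant allows us to put $h(\iota_j)=b$ and $\rho(\iota_j)=c$.

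As $\partial\zeta(\iota_j)$ is locally constant, $Y_j$ has a partition into open sets $O$ on each of which $\zeta(\iota_j)$ is a single chain of $Y^O$ with constant boundary.

\smallskip
{\em Step 1: $\zeta(\iota_j)$ is tame over a dense $G_\delta$ subset $G$ of $Y_j$.}
Fix one of the sets $O$. Let $D=\coprod_{N\ge0}(\Q\times Y_{j+1})^N$, with $\Q$ discrete, be the Polish space of formal linear combinations of $(j+1)$-simplices. Write $[b]\in C_{j+1}(Y)$ for the chain defined by $b\in D$. Consider, for $(\sigma,\sigma',b)\in O\times O\times D$, the equation
\begin{equation}\label{filling}
\partial[b]=\zeta(\sigma)-\zeta(\sigma').
\end{equation}
It involves a finite list of $j$-simplices, each of which depends continuously on $(\sigma,\sigma',b)$. Its validity depends only on the coefficients of $b$ and on the {\em pattern} which records the coincidences in this list. The pattern is a Borel function with values in a countable set, so (\ref{filling}) is a Borel condition.

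Write $\sigma\sim\sigma'$ if (\ref{filling}) has a solution $b$. This is an analytic equivalence relation on $O$. For a fixed $\sigma_0\in O$, the homology class of the cycle $\zeta(\sigma)-\zeta(\sigma_0)$ determines the equivalence class of $\sigma$. Hence there are fewer than $\fc$ classes. By (D2), every nonempty open subset of $O$ meets some class in a non-meagre set. By (D1), that class is comeagre in a smaller nonempty open set. We can therefore find disjoint open sets $O_i\subset O$ with dense union, and points $\sigma_i$ whose class is comeagre in $O_i$.

By (D3), there is a Baire measurable map $b\colon O_i\to D$ such that $(\sigma,\sigma_i,b(\sigma))$ satisfies (\ref{filling}) whenever $\sigma\sim\sigma_i$. By (D1), there is a dense $G_\delta$ subset $G_i\subset O_i$, contained in the class of $\sigma_i$, on which both $b$ and the pattern are continuous. Then $b$ defines an element of $\cC_{j+1}(G_i)$. Since the pattern is locally constant, the pointwise equations (\ref{filling}) give an equality of families,
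$$\partial b=\zeta(\iota_j)|_{G_i}-\zeta(\sigma_i).$$
We take for $G$ the union of the sets $G_i$, over all $i$ and all $O$.

\smallskip
{\em Step 2: every cycle $z\in\cC_j(S)$ is tame.}
The statement is local, so we may assume that $z$ is a cycle of $C_j(Y^S)$. By simplicial approximation, $z$ is homologous to $f_*c$, where $f\colon K\to Y^S$ is defined on a finite ordered simplicial complex and $c=\sum\lambda_xx$ is a cycle formed of non-degenerate simplices. By Lemma~\ref{position}, we may assume that each $f(x)$ takes its values in $G$. Since $f_*c$ is a cycle,
$$f_*c=\zeta(f_*c)=\sum\lambda_x\,f(x)^*\bigl(\zeta(\iota_j)|_G\bigr),$$
which is tame by Step 1.

\smallskip
{\em Step 3.}
For each $O$ and any $\sigma_0\in O$, the family $\zeta(\iota_j)|_O-\zeta(\sigma_0)$ is a cycle. It is tame by Step 2. Hence $\zeta(\iota_j)$ is tame.
\end{proof}

\begin{proposition}\label{vanishing}
Let $n\ge1$ and suppose that $\dim H_j(Y)<\fc$ for all $j\le n$. Then for every $k$ there is an $m\ge k$ such that $H^n(\pi^r_{k,m})=0$ for all $r\ge1$.
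\end{proposition}

\begin{proof}
Let $h$ and $\rho$ be given by Proposition~\ref{contraction}. For $m\geq k$ large enough, the subcomplex $F=F(m)$ has the following properties.
\begin{enumerate}
\item For $j=n-1,n$, the restriction of $h(\iota_j)$ to $F_j$ is a chain $h_j\in C_{j+1}(Y^{F_j})$, each of whose simplices has constant projection to $Y(k)$.
\item The restriction of $\rho(\iota_n)$ to $F_n$ is a constant chain $\rho_n$.
\item In $C_n(Y^{F_n})$ we have
\begin{equation}\label{identity}
\partial h_n+\sum_{i=0}^n(-1)^i\,d_i^*h_{n-1}=\iota_n|_{F_n}-\rho_n ,
\end{equation}
where $d_i\colon F_n\to F_{n-1}$ are the face maps.
\end{enumerate}
Indeed, these conditions hold on small neighbourhoods of the base points, and they persist under restriction.

Let $T=Y\times_{Y(k)}\dots\times_{Y(k)}Y$ be the $r$-fold fibre power. If $\phi\colon S\to Y_l$ is continuous and $p_k\phi$ is constant, then $\phi\times\dots\times\phi$ maps $S^r$ to $T_l$. For $\alpha\in C^l_{\lc}(T)$, we may thus define a locally constant function on $S^r$ by
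$$(\alpha,\phi)=\alpha\circ(\phi\times\dots\times\phi).$$
Extend this pairing linearly to chains of such simplices. It is natural in $S$, and it satisfies $(\alpha,\partial c)=(\delta\alpha,c)$.

Let $\alpha\in C^n_{\lc}(T)$ be a cocycle and put $\beta=(\alpha,h_{n-1})\in C^{n-1}_{\lc}(F^r)$. Pairing $\alpha$ with (\ref{identity}) gives
$$\delta\beta=\alpha|_{F^r}-(\alpha,\rho_n).$$
The last term is a constant cochain and a cocycle. Constant cochains form a subcomplex isomorphic to $C^*(\mathrm{pt})$, so this term is the coboundary of a constant cochain. Hence $H^n_{\lc}(T)\to H^n_{\lc}(F^r)$ is zero. We conclude by the naturality of integration and by Lemma~\ref{injective}, applied to $(\Lambda V/(V(m)))^{\otimes r}$.
\end{proof}

\section{Nilpotent coverings and tensor powers}\label{sec:tensor}

Let $\fn$ be a nilpotent Lie algebra of finite dimension $k$.

\begin{definition}
An $\fn$-module is {\em locally nilpotent} if it is a union of finite dimensional submodules on which $\fn$ acts nilpotently. It is {\em cofinite} if, in addition, its space of invariants is finite dimensional.
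\end{definition}

\begin{lemma}\label{cofinite}\mbox{}
\begin{enumerate}
\item[(i)] Cofinite modules are stable under submodules, quotients, finite sums, and tensor products with finite dimensional nilpotent modules. Their cohomology is finite dimensional.
\item[(ii)] If $N$ is locally nilpotent and infinite dimensional, then $N^{\otimes(k+1)}$ is not cofinite.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cU$ be the enveloping algebra of $\fn$, let $I$ be its augmentation ideal, and set $\cO=\varinjlim(\cU/I^j)^\sharp$. If $Q$ is locally nilpotent, a linear retraction $p\colon Q\to Q^{\fn}$ defines a morphism of modules
\begin{equation}\label{embedding}
Q\longrightarrow\cO\otimes Q^{\fn},\qquad x\longmapsto\bigl(u\mapsto p(ux)\bigr).
\end{equation}
It is injective on invariants, and hence injective.

(i) The ring $\cO^\sharp=\varprojlim\cU/I^j$ is Noetherian, since its associated graded ring is a quotient of the enveloping algebra of $\operatorname{gr}\fn$. A submodule of $\cO$ is determined by its orthogonal, which is a one-sided ideal of $\cO^\sharp$. Thus $\cO$ is Artinian. By (\ref{embedding}), the cofinite modules are exactly the Artinian locally nilpotent modules, and the stability properties follow.

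The complex $C^*(\fn;\cO)$ is the polynomial de Rham complex of the unipotent group of $\fn$, so its cohomology is $\Q$, in degree $0$. For $Q$ cofinite, the cokernel of (\ref{embedding}) is cofinite. Dimension shifting then shows that each $H^i(\fn;Q)$ is finite dimensional.

(ii) Denote by $Q_j\subset Q$ the subspace annihilated by $I^j$. By the Poincar\'e-Birkhoff-Witt theorem, $\dim\cU/I^j\le j^k$. Hence (\ref{embedding}) gives $\dim Q_j\le j^k\dim Q^{\fn}$.

On the other hand, $N_j=N_{j+1}$ implies $N_j=N$, so $\dim N_j\ge j$ for all $j$. Let $r=k+1$ and $Q=N^{\otimes r}$. Since $(N_j)^{\otimes r}\subset Q_{rj}$, we get $j^{k+1}\le(rj)^k\dim Q^{\fn}$ for all $j$. Therefore $Q^{\fn}$ is infinite dimensional.
\end{proof}

Consider now a Sullivan algebra $\Lambda W=\Lambda T\otimes\Lambda T'$, where $T=W(m)$ and $\Lambda T'=\Lambda W/(T)$. Let $\mathfrak t$ be the nilpotent Lie algebra dual to $T^1$. The components of $d$ in $T^1\otimes\Lambda T'$ make each $H^j(\Lambda T')$ a locally nilpotent $\mathfrak t$-module. This is the holonomy representation \cite[Chapter 4]{FHT2}. The filtration by the degree in $\Lambda T$ gives a first quadrant spectral sequence
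\begin{equation}\label{spectral}
E_2^{i,j}=H^i\bigl(\Lambda T\otimes H^j(\Lambda T')\bigr)\Longrightarrow H^{i+j}(\Lambda W),\qquad E_2^{0,j}=H^j(\Lambda T')^{\mathfrak t}.
\end{equation}

\begin{lemma}\label{kernel}
If $H^j(\Lambda W)$ is finite dimensional for all $j<q$, then the kernel of $H^q(\Lambda W)\to H^q(\Lambda W/(W(m)))$ is finite dimensional for every $m$.
\end{lemma}

\begin{proof}
Filter the complex $\Lambda T\otimes H^j(\Lambda T')$ by the degree in $\Lambda T^1$. The resulting spectral sequence has second term $H^*\bigl(\mathfrak t;H(\Lambda T^{\ge2})\otimes H^j(\Lambda T')\bigr)$, and $H(\Lambda T^{\ge2})$ is of finite type. By Lemma~\ref{cofinite}(i), if the term $E_2^{0,j}$ of (\ref{spectral}) is finite dimensional, then so is $E_2^{i,j}$ for every $i$.

Let $j<q$, and suppose that all the terms in the rows below $j$ are finite dimensional. Then $E_\infty^{0,j}$ has finite codimension in $E_2^{0,j}$. It is also a quotient of $H^j(\Lambda W)$, so $E_2^{0,j}$ is finite dimensional. By induction, $E_2^{i,j}$ is finite dimensional for all $j<q$ and all $i$. The kernel in the statement has a finite filtration with quotients $E_\infty^{i,q-i}$, $i\ge1$, and the result follows.
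\end{proof}

\begin{proposition}\label{nonvanishing}
Suppose that $U=V(k)\subset V^1$, and write $\Lambda W=\Lambda V/(U)$. Suppose that $q$ is the least integer for which $H^q(\Lambda W)$ is infinite dimensional. Then there is an $r$, with $1\le r\le k+1$, such that $H^{rq}(\pi^r_{k,m})\ne0$ for all $m\ge k$.
\end{proposition}

\begin{proof}
Let $\fn$ be the Lie algebra dual to $U$, and let $N=H^q(\Lambda W)$. Let $r$ be the least integer such that $N^{\otimes r}$ is not cofinite. By Lemma~\ref{cofinite}(ii), $1\le r\le k+1$.

Let $\tau\subset\Lambda W$ be the subcomplex formed by the elements of degree less than $q$ and by the cocycles of degree $q$. For $w\in\Lambda W$, the differential of $\Lambda V=\Lambda U\otimes\Lambda W$ has the form
$$d(1\otimes w)=1\otimes\bar dw+\sum_{i=1}^k v_i\otimes\theta_i(w)+\Omega ,$$
where the $\theta_i$ commute with $\bar d$ and $\Omega\in\Lambda^{\ge2}U\otimes(\Lambda W)^{<|w|}$. Hence $\Lambda U\otimes\tau$ is a differential $\Lambda U$-submodule of $\Lambda V$. Its $r$-th tensor power over $\Lambda U$,
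$$P=\Lambda U\otimes\tau^{\otimes r},$$
is a subcomplex of the source of $\pi^r_{k,m}$.

Filtering $P$ by the degree in $\Lambda U$, we obtain a spectral sequence with
$$E_2^{i,j}=H^i\Bigl(\fn;\bigl[H^{\le q}(\Lambda W)^{\otimes r}\bigr]^j\Bigr).$$
For $j<rq$, the module of coefficients is a finite sum of tensor products of at most $r-1$ copies of $N$ with finite dimensional nilpotent modules. It is cofinite by the choice of $r$, so $E_2^{i,j}$ is finite dimensional. On the other hand, $E_2^{0,rq}=(N^{\otimes r})^{\fn}$ is infinite dimensional. Therefore the image $E_\infty^{0,rq}$ of $H^{rq}(P)\to N^{\otimes r}$ is an infinite dimensional space of invariants.

Let $\kappa\colon N\to H^q(\Lambda V/(V(m)))$ be induced by the projection. By Lemma~\ref{kernel}, $\ker\kappa$ is finite dimensional, so it lies in a finite dimensional submodule $N'\subset N$. Then
$$\ker\kappa^{\otimes r}\subset\sum_{i=1}^rN^{\otimes(i-1)}\otimes N'\otimes N^{\otimes(r-i)} .$$
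The right-hand side is cofinite, so it cannot contain $E_\infty^{0,rq}$. Thus some class of $H^{rq}(P)$ has a nonzero image in $H^q(\Lambda V/(V(m)))^{\otimes r}$. By the K\"unneth formula, $H^{rq}(\pi^r_{k,m})\ne0$.
\end{proof}

\section{The homology of the realization}\label{sec:proofs}

In this section $X$ is connected with finite Betti numbers, and $\Lambda V$ is its minimal model. By Theorem~\ref{known}, $Y\simeq\Q_\infty X\simeq\langle\lasu_X^a\rangle$.

\begin{proof}[Proof of Theorem~\ref{obstruction}]
We may assume that $U=V(k)$ and that $q$ is minimal. Then $q\ge1$. Let $r\le k+1$ be given by Proposition~\ref{nonvanishing}. The conclusion of Proposition~\ref{vanishing} fails in degree $rq$. Hence $\dim H_n(Y)\ge\fc$ for some $n\le rq$, and the opposite inequality always holds.
\end{proof}

Let $u_1,u_2,\dots$ be the elements of degree one of the chosen basis of $V$, in their given order, and put $A_i=\Lambda V/(u_1,\dots,u_i)$. The element $u_i$ is a cocycle of $A_{i-1}$, and the exact sequence $0\to u_iA_{i-1}\to A_{i-1}\to A_i\to0$ gives the Wang sequence
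\begin{equation}\label{wang}
H^j(A_{i-1})\longrightarrow H^j(A_i)\stackrel{\theta}{\longrightarrow}H^j(A_i)\longrightarrow H^{j+1}(A_{i-1}),
\end{equation}
in which $\theta$ is locally nilpotent. We also make two observations.
\begin{enumerate}
\item[(O1)] If $V$ is of finite type, then (a) holds. This follows from (\ref{dictionary}) and from the fact that $\Lambda V\to C^*(Y)$ is a quasi-isomorphism.
\item[(O2)] If $\dim V^1=l<\infty$ and $H(A_l)$ is of finite type, then $V$ is of finite type. Indeed, $A_l=\Lambda V^{\ge2}$ is a simply connected minimal Sullivan algebra, and \cite[Proposition 12.2]{FHT} applies.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main}]
The two cases are clearly exclusive. By (O1), it suffices to prove (b) when $V$ is not of finite type.

Let $e_i$ be the top degree of $H(A_i)$, so that $e_0=e$. A locally nilpotent operator on a nonzero space is not injective, so (\ref{wang}) gives $e_i\le e_{i-1}$. If $H(A_i)$ is finite dimensional, then $\theta$ is not surjective in degree $e_i$, and (\ref{wang}) gives $e_i<e_{i-1}$.

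Suppose that all the $H(A_i)$ were finite dimensional. Then $\dim V^1\le e$, and $V$ would be of finite type by (O2). Hence there is a least $k\ge1$ such that $H(A_k)$ is infinite dimensional. We have $e_k\le e_{k-1}\le e-k+1$, so $H^q(A_k)$ is infinite dimensional for some $q\le e-k+1$.

In particular $V^{\le e}$ is infinite dimensional, which by (\ref{dictionary}) is the first assertion of (b). The second follows from Theorem~\ref{obstruction}, since
$$(k+1)q\le(k+1)(e-k+1)\le(e+2)^2/4 .$$

Finally, $X$ is $\Q$-good exactly in case (a), and then $\Q_\infty X$ is nilpotent. Conversely, if $\Q_\infty X$ is nilpotent, then it is $\Q$-good \cite[V.3]{BK}, and so is $X$ \cite[I.5.2]{BK}.
\end{proof}

\begin{corollary}
Let $X$ be a finite connected complex with $H_1(X)\ne0$ and nonzero Euler characteristic. Then $\dim H_n(\Q_\infty X)=\fc$ for some $n\le2\dim X$.
\end{corollary}

\begin{proof}
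If $H(A_1)$ were finite dimensional, (\ref{wang}) would give $\chi(X)=0$. As $e_1\le\dim X$, Theorem~\ref{obstruction} applies with $k=1$ and some $q\le\dim X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finitetype}]
Assume that $\dim H_n(Y)<\fc$ for all $n$. By Theorem~\ref{obstruction}, $H(\Lambda V/(U))$ is of finite type for every finite dimensional $U\subset V^1$ with $dU\subset\Lambda U$. By (O1) and (O2), it is enough to prove that $V^1$ is finite dimensional. The last assertion of the theorem then follows as in the previous proof.

\smallskip
$\bullet$ {\em Suppose that $\pi_1(X)$ is solvable.} The pronilpotent Lie algebra $(V^1)^\sharp$ is the Malcev Lie algebra of $\pi_1(X)$, so it is solvable. If it is infinite dimensional, let $J$ be the last term of finite codimension in its closed derived series. The orthogonal $U\subset V^1$ of $J$ is finite dimensional and satisfies $dU\subset\Lambda U$. But $H^1(\Lambda V/(U))$ is the continuous dual of $J/\overline{[J,J]}$, which is infinite dimensional. This is a contradiction.

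\smallskip
$\bullet$ {\em Suppose that $|X|$ has category $c<\infty$.} Then the projection $\Lambda V\to\Lambda V/\Lambda^{>c}V$ has a retraction in the derived category of $\Lambda V$-modules \cite[Chapter 9]{FHT2}. Hence, for every semifree $\Lambda V$-module $P$,
\begin{equation}\label{cat}
H(P)\longrightarrow H(P/\Lambda^{>c}V\cdot P)\quad\text{is injective.}
\end{equation}
We show that every integer $k\le\dim V^1$ satisfies $k\le c$.

Let $D=(\Lambda V)^\sharp$, let $P\to D$ be a semifree resolution, and let $C$ be its cone. Each module $Q\in\{P,D,C\}$ is free over the exterior algebra $\Lambda(u_1,\dots,u_k)$. For $i\le k$, put $Q_i=Q/(u_1,\dots,u_i)Q$. Multiplication by the cocycle $u_1\cdots u_i$ identifies $Q_i$, up to a shift, with $u_1\cdots u_iQ$. For $Q=D$, this submodule is $A_i^\sharp$.

Each pair $(Q_{i-1},Q_i)$ has a Wang sequence as in (\ref{wang}). Its operator $\theta$ is locally nilpotent on $H(P_i)$, since $P_{i-1}$ is semifree over $\Lambda u_i$. It is locally nilpotent on $H(D_i)$, since it is, up to sign, the transpose of a locally nilpotent operator on the finite type space $H(A_i)$. Hence it is locally nilpotent on $H(C_i)$. If $H(C_{i-1})=0$, it is also bijective on $H(C_i)$, and so $H(C_i)=0$. By induction, $H(C_k)=0$.

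Thus, with $\omega=u_1\cdots u_k$, the map $\omega P\to\omega D=A_k^\sharp$ is a quasi-isomorphism. The augmentation is a cocycle of $A_k^\sharp$ whose class in $H(D)$ is nonzero. It follows that $\omega P\subset\Lambda^{\ge k}V\cdot P$ contains a cocycle whose class in $H(P)$ is nonzero. By (\ref{cat}), $k\le c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{counit}]
If the counit is a quasi-isomorphism, then $L$ is a Lie model of $X=\langle L\rangle$. Hence $\widetilde H_*(X)$ is the suspension of the homology of $Z$ for the linear part of $d$ \cite[Section 1]{FFM}, and it is finite dimensional. Moreover $\langle\lasu_X^a\rangle\simeq X$. This excludes case (b) of Theorem~\ref{main}, so $H(L)$ is of finite type.

Conversely, let $L^n$ be the closed lower central series, so that $H(L)=\varprojlim H(L/L^n)$. If $H(L)$ is of finite type, each $H_i(L)$ embeds in some $H_i(L/L^n)$. Then $L$ is homologically nilpotent, and the counit is a quasi-isomorphism by the equivalence of \cite{FFM} recalled in the Introduction.
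\end{proof}

\section{Examples and sharpness}\label{sec:examples}

We use the tower lemma of Bousfield and Kan \cite[III.6.4]{BK}. It says that if $X$ maps to a tower of fibrations $\{X_l\}$ of nilpotent rational spaces, and if $H_n(X)\to\{H_n(X_l)\}$ is a pro-isomorphism for all $n$, then $X\to\varprojlim X_l$ is equivalent to the $\Q$-completion.

For $1\le k\le\infty$, let $\Gamma_k$ be the rational vector space with basis $t_1,t_2,\dots$ of cardinality $k$, written multiplicatively. It acts on $M=\Q[[s]]$, with $t_i^\lambda$ acting as multiplication by $(1+is)^\lambda$. More generally, let $R$ be a tensor product over $\Q$ of power series rings in disjoint sets of variables, and let $s_1,\dots,s_w$ be all these variables. We let $t_i^\lambda$ act on $R$ as multiplication by $\prod_j(1+is_j)^\lambda$, and we put $J_l=(s_1^l,\dots,s_w^l)\subset R$.

\begin{lemma}\label{powers}
If $w\le k$, then $H_n(\Gamma_k;R)\to\{H_n(\Gamma_k;R/J_l)\}_l$ is a pro-isomorphism for all $n$. If moreover $k<\infty$, then $H_n(\Gamma_k;R)$ is finite dimensional.
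\end{lemma}

\begin{proof}
The $R$-module $H_*(\Gamma_k;R)$ is annihilated by the elements $t_i-1=\sum_{p=1}^wi^p\sigma_p$, where the $\sigma_p$ are the elementary symmetric functions of the $s_j$. Taking $i=1,\dots,w$ and inverting a Vandermonde matrix, we see that it is annihilated by all the $\sigma_p$. Hence it is annihilated by each $s_j^w$.

The Koszul complex is a finite resolution of $J_l$ by sums of copies of $R$. The inclusion $J_{l+w}\subset J_l$ lifts to these resolutions as multiplication by nonempty products of the $s_j^w$, and these induce zero on $H_*(\Gamma_k;R)$. By the hyperhomology spectral sequence, the tower $\{H_n(\Gamma_k;J_l)\}_l$ is pro-zero. This gives the first assertion.

In particular, $H_n(\Gamma_k;R)$ embeds in some $H_n(\Gamma_k;R/J_l)$, which is finite dimensional for $k<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}(ii)]
Let $G=M\rtimes\Gamma_\infty$. It is metabelian and not nilpotent, and it is the inverse limit of the rational nilpotent groups $G_l=(M/s^lM)\rtimes\Gamma_\infty$.

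The homology $H_w(M)=\Lambda^wM$ of the abelian group $M$ is a natural direct summand of $R=M^{\otimes w}$, and $(M/s^lM)^{\otimes w}=R/J_l$. By Lemma~\ref{powers} and the Hochschild-Serre spectral sequence, $H_n(G)\to\{H_n(G_l)\}$ is a pro-isomorphism for all $n$. The tower lemma then shows that $BG\to\Q_\infty BG$ is a weak equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}(i)]
Put $k=\lfloor e/2\rfloor$, $q=e-k+1$ and $\Gamma=\Gamma_k$. Then $q\ge k+1\geq 2$ and $(k+1)(q-1)=\lfloor(e+1)^2/4\rfloor$.

\smallskip
$\bullet$ {\em The completion.}
Let $T_l$ be the realization of the free graded Lie algebra on $M/s^lM$, placed in degree $q-1$, with zero differential. It is a rational wedge of $q$-spheres with a pointed action of $\Gamma$. The Borel constructions $X_l=E\Gamma\times_\Gamma T_l$ form a tower of fibrations of nilpotent rational spaces.

The limit $X_\infty$ of this tower has fundamental group $\Gamma$, and $X_\infty\to B\Gamma$ has a section. The higher homotopy groups of $X_\infty$ are concentrated in the degrees $w(q-1)+1$, $w\ge1$. In such a degree, the homotopy group is $\varprojlim_l\mathbb L^w(M/s^lM)$, which is a direct summand of the $\Gamma$-module $\Q[[s_1,\dots,s_w]]$. In particular, $\pi_q(X_\infty)=M$.

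\smallskip
$\bullet$ {\em The finite complex.}
Let $\Pi=\Z^k\subset\Gamma$ be generated by the $t_i$, and let $M_0\subset M$ be the $\Q\Pi$-submodule generated by $1$. It is the quotient of $\Q\Pi$ by the regular sequence $t_i-1-i(t_1-1)$, $2\le i\le k$. Thus it has a Koszul resolution of length $k-1$.

We build $X$ from $(S^1)^k\vee S^q$ by attaching finitely many cells of dimensions $q+1,\dots,q+k-1=e$. They are attached so that the rational cellular chains of the universal cover $\widetilde X$, relative to $\mathbb R^k$, form this resolution shifted by $q$. This is possible because the attaching spheres have dimension at most $q+k-2\le2q-2$, and in this range the rational Hurewicz map of a $(q-1)$-connected space is bijective. The reduced homology of $\widetilde X$ is then $M_0$, in degree $q$.

The section and the element $1\in M$ define a map $(S^1)^k\vee S^q\to X_\infty$. It extends to $X$, because the relations of $M_0$ hold in $M$ and $\pi_i(X_\infty)=0$ for $q<i<2q-1$.

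We have $M_0/s^lM_0=M/s^lM$, and $s=t_1-1$ annihilates $H_*(\Pi;M_0)$. Hence $H_*(\Pi;M_0)\to\{H_*(\Pi;M/s^lM)\}$ is a pro-isomorphism. Moreover, $\Pi$ and $\Gamma$ have the same homology with coefficients in a nilpotent rational $\Gamma$-module. Comparing Serre spectral sequences, we see that the tower lemma applies. Thus $\Q_\infty X\simeq X_\infty$. Since $\pi_q(X_\infty)$ is infinite dimensional, $X$ satisfies (b).

\smallskip
$\bullet$ {\em The homology.}
Apply the Serre spectral sequence to the stages of the Postnikov tower of $X_\infty$. This shows that $H_n(X_\infty)$ has a finite filtration whose quotients are subquotients of groups $H_i(\Gamma;Q)$. Here $Q$ is either $\Q$, or a direct summand of a tensor product of homotopy groups whose degrees $w_\nu(q-1)+1$ add up to at most $n$.

In the second case, $Q$ is a direct summand of a ring $R$ as above, with $w=\sum w_\nu$ variables, and $w(q-1)<n$. If $n\le(k+1)(q-1)$, this forces $w\le k$. By Lemma~\ref{powers}, $H_n(X_\infty)$ is then finite dimensional.
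\end{proof}

\end{document}
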